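# The sample complexity of learning a convex subgaussian class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, how many samples are needed to learn an arbitrary convex subgaussian class under the squared loss when the model may be wrong. The answer is given neither by the Gaussian width, which governs the known upper bounds, nor by the local entropy, which governs the known lower bounds. It involves a new geometric parameter, the *overlap dimension*. We also show that empirical risk minimization is minimax optimal among proper procedures for every convex subgaussian class whose dimension is at most a constant fraction of the sample size. Improper procedures can be polynomially better than all proper ones.

## 1. The problem and the results

### 1.1 Setting

Let $X\sim\mu$ take values in a standard Borel space. Write $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $B$ for the norm, inner product and unit ball of $L_2(\mu)$. Put $\|Z\|_{\psi_2}=\inf\{c:\mathbb E e^{Z^2/c^2}\le2\}$.

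Throughout, $F\subset L_2(\mu)$ is closed and convex, has diameter $\Delta\in(0,\infty]$, and is $L$-subgaussian: $\|h\|_{\psi_2}\le L\|h\|$ for all $h\in F-F$. Since $F-F$ is convex and symmetric, this inequality extends to its closed linear span $\mathcal V$. Constants $c,C,C_1,\dots$ are positive and depend only on $L$.

For a target $Y$, let $R(f)=\mathbb E(Y-f(X))^2$, and let $f^*$ minimize $R$ on $F$. By convexity,
$$\|f-f^*\|^2\le R(f)-R(f^*)\qquad(f\in F).\tag{1}$$
Fix $\sigma\ge0$. The target is *admissible* if $\|Y-f^*(X)\|_{\psi_2}\le\sigma$.

A *procedure* is a possibly randomized map from $N$ independent copies of $(X,Y)$ to a function $\hat f\in L_2(\mu)$. It is *proper* if $\hat f\in F$. Fix $0<\delta\le1/8$ and put $\ell=\log(1/\delta)$. The *minimax accuracy* $\mathcal E_N$ is the infimum of the $\varepsilon$ for which some procedure satisfies
$$\mathbb P\big(R(\hat f)-R(f^*)>\varepsilon\big)\le\delta\quad\text{for every admissible }Y.$$
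Restricting to proper procedures defines $\mathcal E_N^{\rm prop}$.

Let $w(U)=\mathbb E\sup_{u\in U}G_u$ be the Gaussian width, and let $K_r=(F-F)\cap rB$. The *local entropy* $H(r)$ is the supremum of $\log|A|$ over sets $A\subset F\cap(f+rB)$, $f\in F$, whose points are at least $r/2$ apart.

### 1.2 Previous results

Lecué and Mendelson [LM] asked for the best accuracy at a given confidence, and whether empirical risk minimization (ERM) attains it. Their definition of a procedure is the proper one. Their estimates show that ERM has accuracy $Cr^2$ once
$$N\ge C\Big(1+\frac{\sigma^2}{r^2}\Big)\Big(\frac{w(K_r)^2}{r^2}+\ell\Big).\tag{2}$$
For noisy problems they proved matching lower bounds at very high confidence, and at constant confidence when Sudakov's inequality is sharp. Lugosi and Mendelson [LuM] obtained Rademacher analogues of (2) under heavy tails. Bartl and Mendelson [BM] obtained the Gaussian bound under heavy tails, with an additional entropy condition.

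When the model is correct, the rate is given by the local entropy. Mendelson [M2] proved this for symmetric convex subgaussian classes, up to a small remainder; see also [Ne, PN]. For wrong models, Rakhlin, Sridharan and Tsybakov [RST] gave distribution-free entropy bounds and examples in which the rate is slower. To my knowledge, no matching bounds valid for every convex subgaussian class were known.

### 1.3 New results

For $v\in\mathcal V$ define
$$[v]_r=\frac1r\sup_{t\in K_r}\langle v,t\rangle,\qquad S_r=\{v\in\mathcal V:\ [v]_r\ge40,\ \|v\|\le\sigma/r\}.$$

**Definition.** The *overlap dimension* $D(r)$ is the supremum of the $m\ge0$ for which some finitely supported law on $S_r$ satisfies
$$\mathbb E\,e^{m\langle v,v'\rangle}\le e^m,\tag{3}$$
where $v,v'$ are independent with that law. If $S_r$ is empty, $D(r)=0$.

Thus $D(r)$ measures how many vectors can each correlate well with the localized class while correlating little with one another. By convexity, $H$ and $D$ are non-increasing. Put
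$$N_*(r)=\Big(1+\frac{\sigma^2}{r^2}\Big)\big(H(r)+\ell\big)+\frac{\sigma^2}{r^2}D(r).$$

**Theorem 1.** For all $F,\mu,\sigma,\delta$ as above and every $r>0$:

* **(a)** If $N\ge CN_*(r)$, then $\mathcal E_N\le Cr^2$.
* **(b)** If $(1+\sigma^2/\Delta^2)\,\ell\le N<N_*(r)/44$, then $\mathcal E_N\ge cr^2$.

There are no logarithmic losses, and no assumptions of symmetry, boundedness, finite dimension or regular entropy. The side condition in (b) says that $\delta\ge e^{-N}$ and that, up to a constant, the sample is large enough to tell some two members of $F$ apart.

For $t\ge1$ and $tr\le\sigma$ we have $N_*(tr)\le2N_*(r)/t^2$. Hence, under the side condition,
$$\mathcal E_N\asymp\inf\{r^2:N_*(r)\le N\}$$
whenever the right side is at most $c\sigma^2$. Since $N_*$ involves only the Hilbert geometry of $F$, isometric $L$-subgaussian classes have the same sample complexity up to constants.

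The quantity in (3) is the second moment used for lower bounds in signal detection [IS]. The main point of Theorem 1 is that it also gives a *sufficient* condition for learning.

For proper procedures the Gaussian width reappears. For $\sigma>0$ and a finite-dimensional subspace $E\subset\mathcal V$ with orthogonal projection $P_E$, let
$$s_N(E)=\inf\Big\{s>0:\ \sup_{f\in F}w\big(P_E((F-f)\cap sB)\big)\le s^2\sqrt N/\sigma\Big\}.$$
For $E=\mathcal V$ this is the fixed point of [LM], in the form used in [M2].

**Theorem 2.** Suppose $\sigma>0$ and $N\ge\sigma^2\ell/\Delta^2$.

* **(a)** If $\dim E\le N$, then $\mathcal E_N^{\rm prop}\ge c\,(s_N(E)^2+\sigma^2\ell/N)$.
* **(b)** If $N\ge C(\dim\mathcal V+\ell)$, then $\mathcal E_N^{\rm prop}\asymp s_N(\mathcal V)^2+\sigma^2\ell/N$, and ERM attains this rate.

In the range of (b), the optimality question of [LM] therefore has a positive answer for every convex subgaussian class. By contrast, least squares can be suboptimal when the model is known to be correct [Ch].

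**Corollary 3.** Let $(e_j)$ be orthonormal with $L$-subgaussian span, and let $F=\{\sum t_je_j:\sum j^{2\alpha}t_j^2\le1\}$ with $\alpha>0$. For fixed $\alpha,\delta$, $\sigma=1$ and large $N$,
$$\mathcal E_N\asymp\begin{cases}N^{-2\alpha/(2\alpha+1)},&\alpha>1/4,\\(\log N/N)^{1/3},&\alpha=1/4,\\N^{-\alpha/(1-\alpha)},&\alpha<1/4,\end{cases}\qquad\text{while}\qquad\mathcal E_N^{\rm prop}\gtrsim N^{-\alpha}.$$

For $\alpha=1/5$, local entropy predicts $N^{-2/7}$ and the true rate is $N^{-1/4}$. No proper procedure beats $N^{-1/5}$, and (2) is vacuous. Gains from improper prediction over constrained least squares were known without moment equivalence [VZ]. Here they occur even for Gaussian designs, and against all proper procedures.

**Scope.** The procedure in Theorem 1 uses $L,\sigma,\delta$ and the inner product on $\mathcal V$, and is not computationally efficient in general. The lower bounds hold even if $\mu$ is known. We do not determine $\mathcal E_N^{\rm prop}$ in general when $\dim\mathcal V\gg N$. Finally, the proof of Theorem C in [LM] lets the target depend on the sample, so it does not bound $\mathcal E_N$ from below and does not conflict with Theorem 1(a).

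## 2. Tools

Besides textbook facts, we use two external results. Write $P_n$ for the empirical mean of $n$ observations.

**Fact A** ([Di], [M1]; both are quoted in [LM, §2]). Let $U\subset\mathcal V\cap B$, $t\ge1$, and $k=w(U)^2+t\le3n$. Let $\xi$ be a subgaussian variable, possibly dependent on $X$. With probability at least $1-e^{-2t}$,
$$\sup_{u\in U}|P_nu^2-\mathbb Eu^2|\le C\sqrt{k/n},\qquad\sup_{u\in U}|P_n\xi u-\mathbb E\xi u|\le C\|\xi\|_{\psi_2}\sqrt{k/n}.$$

**Fact B** (van Handel [vH, Corollary 1.2]). There is a universal $c_0$ with the following property. If $Z\in\mathbb R^d$ is centered and $\mathbb P(|\langle u,Z\rangle|>t)\le2e^{-t^2/2}$ for all unit $u$ and $t\ge0$, then $Z$ can be coupled with a standard Gaussian vector $G$ so that $Z=c_0\mathbb E[G\mid Z]$.

A maximal separated set is a cover. Applying this at the scales $2^jr,\dots,2r,r$ gives, for $f\in F$ and $j\ge0$,
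$$F\cap(f+2^jrB)\ \text{ is covered by }e^{(j+1)H(r)}\text{ balls of radius }r/2.\tag{4}$$

For a finite-dimensional $E\subset\mathcal V$ with orthonormal basis $(e_i)$, put $x_E=\sum_ie_i(X)e_i$. Then $\langle u,x_E\rangle=u(X)$ for $u\in E$.

## 3. The upper bound

We first run ERM on a net. If its output is not good enough, a multiple of its residual lies in $S_r$. Duality supplies a tensor that is large on this residual. Contracting the tensor with data produces a direction in which the risk falls enough.

All tensor norms below are Hilbert–Schmidt norms.

### 3.1 Tensors from duality

**Lemma 4.** Let $E\subset\mathcal V$ be finite-dimensional, and let $m\ge2$ be an integer with $m>D(r)$. For $1\le j\le44m\sigma^2/r^2$ put $k_j=j\lceil m/j\rceil$, so that $\max(m,j)\le k_j\le2\max(m,j)$. There are tensors $T_j\in E^{\otimes k_j}$ of norm at most one such that every $v\in S_r\cap E$ satisfies, for some $j$,
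$$\langle T_j,v^{\otimes k_j}\rangle^2\ge\Big(\frac{k_j}{88m}\Big)^{k_j}.$$

*Proof.* Assume $S_r\cap E\ne\emptyset$. In the Hilbert space $\bigoplus_{j\ge0}E^{\otimes j}$, define $\Phi(v)=(\sqrt{m^j/j!}\;v^{\otimes j})_j$. Then $\langle\Phi(v),\Phi(v')\rangle=e^{m\langle v,v'\rangle}$.

Since $m>D(r)$, every point of the closed convex hull of $\Phi(S_r\cap E)$ has norm at least $e^{m/2}$. Normalizing its point of least norm gives a unit vector $A=(A_j)$ with $\langle A,\Phi(v)\rangle\ge e^{m/2}$ on $S_r\cap E$.

Fix such a $v$. Since $\sum_{j\ge0}2^{-j-1}=1$, some $j$ satisfies
$$\sqrt{m^j/j!}\,\langle A_j,v^{\otimes j}\rangle\ge2^{-j-1}e^{m/2}.$$
We have $j\ne0$ because $e^{m/2}>2$. Using $j!\ge(j/e)^j$,
$$\frac{\sigma^2}{r^2}\ge\langle A_j,v^{\otimes j}\rangle^{2/j}\ge\frac{(j/m)e^{m/j}}{16e}\ge\frac{\max(1,j/m)}{44}.$$
So $j$ lies in the stated range, and $T_j=A_j^{\otimes\lceil m/j\rceil}$ works. ∎

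### 3.2 From a tensor to a direction

**Lemma 5.** Let $T\in E^{\otimes k}$ have norm in $(0,1]$, and let $\tau>0$. Let $Z_1,\dots,Z_k\in E$ be independent, with mean $\theta$ and covariance at most $\tau^2I$. From $T,\tau,Z_1,\dots,Z_k$ one can compute positive semidefinite matrices $M_1,\dots,M_k$ of trace one with the following property. If
$$\langle T,\theta^{\otimes k}\rangle^2\ge q^k\quad\text{and}\quad q\ge60\tau^2,$$
then $\max_i\theta^\top M_i\theta\ge q/30$ with probability at least $1-2e^{-k}$.

*Proof.* Write $T[Q_1,\dots,Q_k]=\langle T,(Q_1\otimes\dots\otimes Q_k)T\rangle$. This is multilinear, and nonnegative on positive semidefinite arguments. Set $Q_i=Z_iZ_i^\top+\tau^2I$ and
$$U_i=T[Q_1,\dots,Q_i,I,\dots,I],\qquad V_i=T[Q_1,\dots,Q_i,\theta\theta^\top,\dots,\theta\theta^\top].$$
The $U_i$ are positive. Under the hypothesis so are the $V_i$, and $U_0\le1$, $V_0\ge q^k$, $U_k=V_k$.

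Define the symmetric matrix $M_i$ by requiring, for all symmetric $Q$,
$$\operatorname{tr}(M_iQ)=T[Q_1,\dots,Q_{i-1},Q,I,\dots,I]/U_{i-1}.$$
It is positive semidefinite, has trace one, and depends on the data only through $Z_1,\dots,Z_{i-1}$. Put $b_i=\theta^\top M_i\theta+2\tau^2$. Given the past, $U_i/U_{i-1}=\operatorname{tr}(M_iQ_i)$ has mean at most $b_i$. Hence
$$\mathbb E\Big[U_k\Big/\prod_ib_i\Big]\le1.\tag{5}$$

Similarly, there is a nonzero positive semidefinite $P$, determined by $\theta$ and the past, with $V_{i-1}=\theta^\top P\theta$ and $V_i=Z_i^\top PZ_i+\tau^2\operatorname{tr}P$. Let $\zeta=Z_i-\theta$. The triangle and Cauchy–Schwarz inequalities give
$$V_{i-1}\le\big(\|P^{1/2}Z_i\|+\|P^{1/2}\zeta\|\big)^2\le V_i\Big(1+\frac{\zeta^\top P\zeta}{\tau^2\operatorname{tr}P}\Big).$$
The last factor has conditional mean at most $2$. Therefore
$$\mathbb E[V_0/V_k]\le2^k.\tag{6}$$

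Apply Markov's inequality to (5) and (6). With probability at least $1-2e^{-k}$,
$$q^k\le(2e)^kU_k\le(2e^2)^k\prod_ib_i.$$
Some $i$ then has $\theta^\top M_i\theta\ge q/(2e^2)-2\tau^2\ge q/30$. ∎

### 3.3 Proof of Theorem 1(a)

Write $H=H(r)$ and $D=D(r)$. Both are finite. Split the sample into three parts of size $n=\lfloor N/3\rfloor$.

**Step 1: ERM on a net.** Let $\mathcal N$ be a maximal subset of $F$ with pairwise distances greater than $r$. For the analysis, fix $f_1\in\mathcal N$ with $\|f_1-f^*\|\le r$, and let
$$U=\{(f-f_1)/\|f-f_1\|:\ f\in\mathcal N\setminus\{f_1\}\}.$$

By (4), at most $e^{(j+1)H}$ of these directions come from points within $2^jr$ of $f_1$. Every other direction $u$ satisfies $f_1+2^jru\in F$ by convexity. By (4) again, $U$ is covered by $2e^{(j+1)H}$ balls of radius $2^{-j-1}$. Dudley's inequality gives $w(U)^2\le C(H+1)$.

Apply Fact A with $t=\ell$ and $\xi=Y-f_1(X)$, for which $\|\xi\|_{\psi_2}\le\sigma+Lr$. With probability at least $1-\delta^2$, the two suprema are at most $1/8$ and $r$. Condition on a first subsample in this event. Then the empirical risk $R_n$ satisfies, for $f\in\mathcal N$,
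$$\big|R_n(f)-R_n(f_1)-R(f)+R(f_1)\big|\le\tfrac18\|f-f_1\|^2+2r\|f-f_1\|.$$
Only finitely many net points can therefore have $R_n(f)\le R_n(f_1)$, so $R_n$ has a minimizer $f_0$ on $\mathcal N$. (If no minimizer exists, the procedure outputs an arbitrary function.)

Put $\Gamma=R(f_0)-R(f^*)$ and $d=\|f_0-f_1\|$. By (1), $d\le\sqrt\Gamma+r$. Define $\theta_0\in\mathcal V$ by $\langle\theta_0,h\rangle=\mathbb E(Y-f_0(X))h(X)$ for $h\in\mathcal V$. Since $f^*-f_1\in K_r$,
$$R(f_1)-R(f^*)\le2\langle\theta_0+f_0-f_1,\,f^*-f_1\rangle\le2r[\theta_0]_r+2rd.$$
Adding $R(f_0)-R(f_1)\le d^2/8+2rd$ and using the bound on $d$, we get
$$\Gamma\le42r^2+4r[\theta_0]_r.\tag{7}$$

Also $[\theta_0]_r\le\|\theta_0\|\le\sigma+\sqrt\Gamma$, so $\Gamma\le C(r^2+\sigma r)$. If $\sigma\le r$, output $f_0$. From now on $\sigma>r$, and therefore
$$\|\theta_0\|\le\|Y-f_0(X)\|_{\psi_2}\le C_1\sigma.$$

**Step 2: reduction to finite dimension.** There is a finite-dimensional $E\subset\mathcal V$ with $\operatorname{dist}(t,E)\le40r^2/\sigma$ for all $t\in K_r$. Otherwise Gram–Schmidt would produce an infinite orthonormal sequence with $(\sigma/r)e_i\in S_r$. Uniform laws on its long initial segments would satisfy (3) for any given $m>0$, contradicting $D<\infty$.

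Fix such an $E$ in advance. Put $\theta=P_E\theta_0$ and $\lambda=[\theta]_r/(40r)$. Then $[\theta_0]_r\le[\theta]_r+40C_1r$, so (7) gives
$$\Gamma\le C(1+\lambda)r^2.\tag{8}$$
If $\lambda\ge C_1$, then $\theta/(\lambda r)\in S_r\cap E$.

**Step 3: candidate directions.** The observable vector $z=(Y-f_0(X))x_E$ has mean $\theta$. By Cauchy–Schwarz, its covariance is at most $C_2\sigma^2I$.

Apply Lemma 4 with $m=\lfloor D\rfloor+\lceil2\ell\rceil$, and discard any zero tensors. Put $\tau_j^2=2C_2\sigma^2k_j/n$. Since $k_j\le88m\sigma^2/r^2$, a large enough constant in the hypothesis ensures
$$32k_j\le n,\qquad\tau_j\le r\sqrt{k_j/m}.$$

For each $j$, form $k_j$ disjoint blocks of size $\lfloor n/k_j\rfloor$ from the second subsample. The block means of $z$ have covariance at most $\tau_j^2I$. Compute the $k_j$ matrices of Lemma 5 from $T_j$, $\tau_j$ and these means. For each matrix $M$, draw $5k_j$ independent vectors from $N(0,M)$ and normalize them. This gives a list $\mathcal U_j$ of $5k_j^2$ unit vectors.

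Suppose $\lambda\ge C_3$, a large constant. By Lemma 4, some $j$, determined by $\theta$, satisfies the hypotheses of Lemma 5 with $q=\lambda^2r^2k_j/(88m)$. If $g\sim N(0,M)$ and $\operatorname{tr}M=1$, then
$$\mathbb P\Big(\langle g,\theta\rangle\ge\tfrac12\sqrt{\theta^\top M\theta},\ \|g\|\le4\Big)\ge0.3-\tfrac1{16}>\tfrac15.$$
Hence, with probability at least $1-3e^{-m}$,
$$\text{some }u\in\mathcal U_j\text{ satisfies }\ \langle\theta,u\rangle\ge\tfrac18\sqrt{q/30}\ge\frac{\lambda r}{412}\sqrt{k_j/m}.\tag{9}$$

**Step 4: validation.** For every $j$ and every $u\in\mathcal U_j$, take the median of $32k_j$ equal-size block means of $\langle z,u\rangle$ on the third subsample. Let $\operatorname{score}(u)$ be this median minus $12\tau_j$.

Each block mean has variance at most $32\tau_j^2$. By the Chebyshev and Hoeffding inequalities,
$$\langle\theta,u\rangle-24\tau_j\le\operatorname{score}(u)\le\langle\theta,u\rangle\tag{10}$$
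except with probability $e^{-4k_j}$. Since $\sum_j5k_j^2e^{-4k_j}\le\sum_je^{-m-j}\le e^{-m}$, all these inequalities hold with probability at least $1-e^{-m}$.

Let $\hat u$ have the highest score, and let $t$ be the positive part of that score. Output
$$\hat f=f_0+t\hat u,$$
or $f_0$ if there are no candidates. By (10),
$$R(f_0)-R(\hat f)=2t\langle\theta,\hat u\rangle-t^2\ge t^2.$$

If $\lambda<C_3$, then (8) bounds the excess risk by $Cr^2$. If $\lambda\ge C_3$, then (9) and (10) give $t\ge c\lambda r$, so
$$R(\hat f)-R(f^*)\le C(1+\lambda)r^2-c^2\lambda^2r^2\le C'r^2.$$
The total failure probability is at most $\delta^2+4e^{-m}\le5\delta^2\le\delta$. ∎

## 4. The lower bound

Again write $H=H(r)$ and $D=D(r)$. A standard Gaussian has $\psi_2$-norm $\sqrt{8/3}$, so noise $N(0,\sigma^2/4)$ is admissible.

### 4.1 Correctly specified targets

Parts (i) and (ii) of the next lemma are in [LM], up to constants. Part (iii) is in [M2] for symmetric classes. Our proof of (iii) borrows the geometric superposition of [DIPW] and the entropy telescoping used for self-similar measures [FH].

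**Lemma 6.**

1. (i) If $N\ge\sigma^2\ell/\Delta^2$, then $\mathcal E_N\ge\sigma^2\ell/(32N)$.
2. (ii) If $\sigma>0$ and $H\ge2+4Nr^2/\sigma^2$, then $\mathcal E_N\ge r^2/16$.
3. (iii) If $H\ge6N$, then $\mathcal E_N\ge r^2/64$.

*Proof.* For $Y=f(X)+W$, with $f\in F$ and $W$ centered and independent of $X$, the excess risk is $\|\hat f-f\|^2$.

(i) We may assume $\sigma>0$. Take $W\sim N(0,\sigma^2/4)$ and two points of $F$ at squared distance $\sigma^2\ell/(8N)$. The Kullback–Leibler divergence between the two samples is $\ell/4$. By the Bretagnolle–Huber inequality, every test errs with probability at least $\delta^{1/4}/4>\delta$ under one of them.

(ii) Take a packing $t_1,\dots,t_M$ as in the definition of $H$, with $\log M\ge2+4Nr^2/\sigma^2$, and the same noise. The sample carries at most $2Nr^2/\sigma^2$ nats about a uniform index. By Fano's inequality, every decoder errs with probability at least $1/2$.

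(iii) Take such a packing with $\log M\ge6N$, and take $W=0$. For independent uniform indices $i_0,i_1,\dots$, let
$$f=0.9\sum_{k\ge0}10^{-k}t_{i_k}=0.9\,t_{i_0}+0.1f'\in F.$$
Here $f'$ has the law of $f$ and is independent of $i_0$. Values of $f$ with different $i_0$ are at least $0.45r-0.2r=r/4$ apart. So an estimate with error less than $r/8$ determines $i_0$.

Fix $X_1,\dots,X_N$. The vector $y=(f(X_i))_{i\le N}$ is bounded. Let $g$ be an independent standard Gaussian vector in $\mathbb R^N$, and put $J(s)=I(y;y+sg)$. The chain rule for mutual information gives
$$J(s)=I(i_0;y+sg)+J(10s).$$
Telescoping and the Gaussian capacity bound give, as $n\to\infty$,
$$\sum_{k=1}^nI(i_0;y+10^{-k}g)\le J(10^{-n})\le nN\log10+O(1).$$
Mutual information is lower semicontinuous under weak convergence, so $I(i_0;y)\le N\log10$. By Fano's inequality, every decoder errs with probability at least $1/2$. ∎

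### 4.2 Misspecified targets

**Proposition 7.** If $\sigma>0$ and $D>\max(6H+1,\,Nr^2/\sigma^2)$, then $\mathcal E_N\ge cr^2$.

*Proof.* Choose $m\ge\max(6H+1,Nr^2/\sigma^2)$ and a law on $S_r$ satisfying (3). All moments $\mathbb E\langle v,v'\rangle^j=\|\mathbb Ev^{\otimes j}\|^2$ are nonnegative. Hence
$$\mathbb Ee^{m|\langle v,v'\rangle|}\le2\,\mathbb E\cosh(m\langle v,v'\rangle)\le2e^m.$$

**Step 1: a common base point.** For each $v$ in the support, choose $f_v,g_v\in F$ with $\|f_v-g_v\|\le r$ and $\langle v,f_v-g_v\rangle\ge36r$. Let $F'$ be the convex hull of these finitely many points. Let $\mathcal N$ and $\mathcal N'$ be maximal subsets of $F'$ with pairwise distances greater than $r$ and $4r$ respectively. By (4), $|\mathcal N|\le e^{3H}|\mathcal N'|$.

For fixed $v$, the points $(g_v+y)/2$, $y\in\mathcal N'$, are more than $2r$ apart. Their nearest points in $\mathcal N$ are therefore distinct. By averaging, some $f_0\in\mathcal N$ is one of these nearest points with probability at least $e^{-3H}$ over $v$.

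On this event, for the corresponding $y$, both $(g_v+y)/2$ and $(f_v+y)/2$ lie within $2r$ of $f_0$. Their inner products with $v$ differ by at least $18r$. So, after replacing $v$ by $-v$ if necessary,
$$\langle v,t_v\rangle\ge9r\quad\text{for some }t_v\in(F-f_0)\cap2rB.\tag{11}$$
Let $\pi$ be the law obtained by conditioning on the event and making these sign changes. Then
$$\mathbb E_{\pi\otimes\pi}e^{m|\langle v,v'\rangle|}\le2e^{m+6H}\le e^{2m}.\tag{12}$$

**Step 2: the targets.** Let $E$ be the span of the support of $\pi$, and let $\epsilon$ be a random sign independent of $X$. Put $\kappa=\min(1,1/c_0)/L$, and apply Fact B to $c_0\kappa\epsilon x_E$. Draw $G$ from the resulting conditional law given $\epsilon x_E$. Then $G$ is standard Gaussian in $E$ and
$$\mathbb E[G\mid\epsilon,X]=\kappa\epsilon x_E.$$

Given $v$, put $u=rv/(2\sigma)$, so that $\|u\|\le1/2$. With an independent standard Gaussian $W$, define
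$$\xi=\langle u,G\rangle+\sqrt{1-\|u\|^2}\,W,\qquad Y=f_0(X)+\frac\sigma4\,\epsilon\,\xi.$$
Then $\mathbb E[Y\mid X]=f_0+\beta v$, where $\beta=\kappa r/8$.

The variable $\xi$ is standard Gaussian. Projection onto $F$ is a contraction, so $\|f^*-f_0\|\le\beta\|v\|\le\sigma/(8L)$. Hence $Y$ is admissible. By (11), the point $f_0+\frac{9\beta}{4r}t_v\in F$ shows that
$$R(f_0)-R(f^*)\ge\tfrac{81}4\beta^2.\tag{13}$$

**Step 3: two posterior samples have small overlap.** Reveal to the learner all $N$ copies of $(X,\epsilon,G,\xi)$. The law of $(X,\epsilon,G)$ does not depend on $v$. By Mehler's formula, the likelihood ratio of one observation with respect to $u=0$ is
$$\sum_{k\ge0}\|u\|^kh_k(\xi)\,h_k(\langle u,G\rangle/\|u\|),$$
where the $h_k$ are the orthonormal Hermite polynomials. Under $u=0$, the product of two such ratios has mean $\sum_k\langle u,u'\rangle^k\le e^{2|\langle u,u'\rangle|}$. The likelihood ratios $\Lambda_v$ of the whole sample therefore satisfy
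$$\mathbb E_0\Lambda_v\Lambda_{v'}\le e^{m|\langle v,v'\rangle|/2}.$$

Put $\Lambda=\mathbb E_\pi\Lambda_v$. Under a law $\mathbb Q$, draw $v\sim\pi$, then the data, then a fresh posterior sample $v'$. The density of $\mathbb Q$ with respect to $\pi\otimes\pi\otimes\mathbb P_0$ is $\Lambda_v\Lambda_{v'}/\Lambda$. By (12),
$$\mathbb E_{\mathbb Q}\big[\Lambda\,e^{m|\langle v,v'\rangle|/2}\big]\le e^{2m}.$$
The quantity $\mathbb E_{\mathbb Q}\log\Lambda$ is a Kullback–Leibler divergence, so it is nonnegative. Jensen's inequality now gives
$$\mathbb E_{\mathbb Q}|\langle v,v'\rangle|\le4.\tag{14}$$

**Step 4: conclusion.** Condition on the internal randomness of the procedure, and write its output as $\hat f=f_0+a\hat u$ with $a\ge0$ and $\|\hat u\|=1$. Let $p$ be the posterior probability of the event $A=\{\langle v,\hat u\rangle\ge4\}$. Then
$$16p^2\le\big\|\mathbb E[v\mathbf 1_A\mid\text{data}]\big\|^2\le\mathbb E\big[|\langle v,v'\rangle|\mid\text{data}\big].$$
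By (14), $\mathbb Q(A)=\mathbb Ep\le1/2$. Outside $A$,
$$R(f_0)-R(\hat f)=2a\beta\langle v,\hat u\rangle-a^2\le16\beta^2.$$
Together with (13), this shows that for some $v$ the excess risk exceeds $4\beta^2=\kappa^2r^2/16$ with probability at least $1/2$. ∎

### 4.3 Proof of Theorem 1(b)

Suppose $\mathcal E_N<cr^2$ with $c$ sufficiently small. Lemma 6(iii) gives $H<6N$, and $\ell\le N$ by assumption. If $\sigma=0$, then $N_*(r)\le7N$, a contradiction.

Otherwise put $x=Nr^2/\sigma^2$. Lemma 6(i) gives $2\le\ell\le x$. Lemma 6(ii) gives $H<2+4x\le5x$. Proposition 7 gives $D\le31x$. Therefore
$$N_*(r)\le7N+\frac{\sigma^2}{r^2}\cdot37x=44N,$$
again a contradiction. ∎

## 5. Proper procedures: proof of Theorem 2

**(a)** We compare a Gaussian parameter with its posterior mean. For linear optimization with an unbounded Gaussian mean, a width lower bound of this kind appears in [YY, Proposition 2.1].

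Lemma 6(i) supplies the term $\sigma^2\ell/N$. Let $0<s<s_N(E)$, and choose $f_0\in F$ with
$$w\big(P_E((F-f_0)\cap sB)\big)>s^2\sqrt N/\sigma.$$
Define
$$\psi(\theta)=\sup_{t\in F-f_0}\big(2\langle\theta,t\rangle-\|t\|^2\big).$$
This function is convex and nonnegative, and $\psi(0)=0$. If $\Pi$ is the projection onto $F-f_0$, then $\nabla\psi=2\Pi$ and $\|\Pi\theta\|^2\le\psi(\theta)$.

Let $\eta\in(0,1)$ be a small constant depending on $L$, and put $\tau=\eta\sigma/\sqrt N$. Draw $\theta\sim N(0,\tau^2I_E)$ and let $Y=f_0(X)+\theta(X)+W$ with independent $W\sim N(0,\sigma^2/4)$. Then $R(f_0)-R(f^*)=\psi(\theta)$. The target is admissible if $\|\theta\|\le\sigma/(6L)$. Since $\dim E\le N$, this holds with probability at least $15/16$ for small $\eta$.

Restricting the supremum to $\eta((F-f_0)\cap sB)$ shows that
$$\Psi:=\mathbb E\psi(\theta)\ge\eta^2s^2.$$
If $\Psi\le256\tau^2$, then $s^2\le256\sigma^2/N$ and Lemma 6(i) suffices. Otherwise, the Gaussian Poincaré inequality gives $\operatorname{Var}\psi(\theta)\le4\tau^2\Psi$, so $\psi(\theta)\ge\Psi/2$ with probability at least $15/16$.

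Given the design, the posterior mean $\bar\theta$ is centered Gaussian with covariance $\tau^2A(I+A)^{-1}$, where $A=4\eta^2P_Nx_Ex_E^\top$. By Fact A with $U=E\cap B$ and $t=2$, we have $A\le(C\eta)^2I$ with probability at least $15/16$. For such designs, convexity gives
$$\mathbb E[\psi(\bar\theta)\mid X_1,\dots,X_N]\le\mathbb E\psi(C\eta\theta)\le C\eta\Psi.$$
For small $\eta$, it follows that $\psi(\bar\theta)\le\Psi/4$ with probability at least $7/8$.

Let $\hat f=f_0+\hat t$ be proper. Given the data, $\theta-\bar\theta$ is symmetric. So with probability at least $1/2$,
$$R(f_0)-R(\hat f)\le2\langle\bar\theta,\hat t\rangle-\|\hat t\|^2\le\psi(\bar\theta).$$
All four events hold together with probability at least $1/4>\delta$. On their intersection the target is admissible and the excess risk is at least $\Psi/4\ge\eta^2s^2/4$.

**(b)** The lower bound is (a) with $E=\mathcal V$. For the upper bound, put $r=C_4(s_N(\mathcal V)+\sigma\sqrt{\ell/N})$ and $U=r^{-1}((F-f^*)\cap rB)$. By convexity, $w((F-f^*)\cap sB)/s$ is non-increasing in $s$. Hence
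$$w(U)\le\min\big(s_N(\mathcal V)\sqrt N/\sigma,\ \sqrt{\dim\mathcal V}\big).$$

Apply Fact A with $t=\ell$ and $\xi=Y-f^*(X)$. For large enough constants, with probability at least $1-\delta$, the empirical and true excess risks differ by at most $r^2/2$ on $F\cap(f^*+rB)$.

Suppose that on this event ERM has excess risk greater than $r^2$. Some point of the segment joining it to $f^*$ has excess risk exactly $r^2$. That point is within $r$ of $f^*$ by (1), and its empirical excess risk is nonpositive by convexity. This is a contradiction. ∎

## 6. Computing the overlap dimension

Suppose $v$ satisfies (3) with $m>0$. Let $g$ be an independent standard Gaussian vector in a finite-dimensional subspace containing the support of $v$, and put $y=\sqrt m\,v+g$. Then
$$\mathrm{KL}(y\,\|\,g)\le\log\big(1+\chi^2(y\,\|\,g)\big)=\log\mathbb Ee^{m\langle v,v'\rangle}\le m.\tag{15}$$

**Proposition 8.** $D(r)\le w(K_r)^2/r^2$.

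*Proof.* The seminorm $[\cdot]_r$ is 1-Lipschitz. Jensen's inequality, (15) and the Gaussian transport inequality give
$$40\sqrt m\le\mathbb E[y]_r\le w(K_r)/r+\sqrt{2m}.\qquad∎$$

Sudakov's inequality gives $H(r)\le Cw(K_r)^2/r^2$. So $N_*(r)$ is always at most a constant times the sample size in (2).

**Proposition 9.** Let $F=\{\sum t_je_j:\sum t_j^2/a_j^2\le1\}$, where $(e_j)$ is orthonormal and $a_j\downarrow0$. Put $b_j=\min(1,a_j^2/r^2)$. For $r\le\sigma/40$,
$$c\sum_{a_j\ge40r^2/\sigma}b_j^2\ \le\ D(r)\ \le\sum_{a_j\ge r^2/\sigma}b_j^2.$$

*Proof.* For the upper bound, let $A$ be diagonal, with entries $b_j$ where $a_j\ge r^2/\sigma$ and zero elsewhere. Each $t\in K_r$ satisfies $\sum t_j^2/b_j\le5r^2$, and its part outside the support of $A$ has norm at most $2r^2/\sigma$. So every $v\in S_r$ satisfies $40\le\sqrt{5\,v^\top Av}+2$, whence $v^\top Av\ge288$.

Use (15) in a subspace that also contains the range of $A$. The variational inequality for relative entropy gives
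$$72m+\tfrac14\operatorname{tr}A\le\tfrac14\mathbb E\,y^\top Ay\le m+\log\mathbb Ee^{g^\top Ag/4}\le m+\tfrac14\operatorname{tr}A+\tfrac18\operatorname{tr}A^2.$$
Hence $m\le\operatorname{tr}A^2$.

For the lower bound, restrict $A$ to the indices with $a_j\ge40r^2/\sigma$. Put $\Sigma=\operatorname{tr}A^2$, which we may assume positive. With independent signs on these indices, let
$$v=40\,\Sigma^{-1/2}\sum_j\epsilon_j\sqrt{b_j}\,e_j.$$
Then $v^\top Av=1600$. The vector $t=rAv/40$ lies in $F\cap rB$ and has $\langle v,t\rangle=40r$. Also $\|v\|^2\le1600/\min_jb_j\le\sigma^2/r^2$, the minimum being over the same indices. Thus $v\in S_r$. Finally,
$$\mathbb Ee^{m\langle v,v'\rangle}=\prod_j\cosh(1600\,mb_j/\Sigma)\le\exp\big(1600^2m^2/(2\Sigma)\big),$$
so (3) holds with $m=2\Sigma/1600^2$. ∎

*Proof of Corollary 3.* For $a_j=j^{-\alpha}$, the classical entropy estimate for ellipsoids gives $H(r)\asymp r^{-1/\alpha}$ as $r\to0$. Proposition 9 gives
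$$D(r)\asymp\begin{cases}r^{-1/\alpha},&\alpha>1/4,\\r^{-4}\log(1/r),&\alpha=1/4,\\r^{4-2/\alpha},&\alpha<1/4.\end{cases}$$
Theorem 1 now yields the stated rates.

For the proper bound take $E=\operatorname{span}(e_1,\dots,e_N)$. Since $F\supset E\cap N^{-\alpha}B$,
$$w(P_E(F\cap sB))\ge\tfrac12\min(s,N^{-\alpha})\sqrt N.$$
Hence $s_N(E)^2\ge N^{-\alpha}/4$, and Theorem 2(a) applies. ∎
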